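\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,enumitem,hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\B}{\mathbb B}
\newcommand{\U}{\mathbb U}
\renewcommand{\H}{\mathbb H}
\newcommand{\Ch}{\widehat{\mathbb C}}
\newcommand{\T}{\mathcal T}
\newcommand{\M}{\mathcal M}
\newcommand{\vn}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Question}[Theorem]{Question}

\title{S\l odkowski's extension theorem fails over the ball and the bidisk}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
S\l odkowski proved that every holomorphic motion of a subset of the Riemann sphere over the disk extends to a motion of the whole sphere. We show that this fails over the ball and over the bidisk. More generally, let $\Omega$ be a bounded symmetric domain, a bounded domain with $C^2$ boundary, or the interior of a compact bordered Riemann surface. We prove that monodromy is the only obstruction to extending motions over $\Omega$ if and only if $\Omega$ is a plane domain. Our example over the ball is a motion of five points, written in terms of Dedekind's $\eta$ function. To show that it does not extend, we adapt the dynamical method by which Gekhtman and Markovic rule out holomorphic retractions onto Teichm\"uller disks. We also show that every Teichm\"uller space $\T_{g,n}$ of dimension at least two receives a holomorphic map from the ball which has no holomorphic lift to Beltrami coefficients.
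\end{abstract}

\section{Introduction}

Let $\Omega$ be a connected complex manifold with base point $\lambda_0$, and let $E\subset\Ch$ have at least three points. A {\em holomorphic motion} of $E$ over $\Omega$ is a map $h:\Omega\times E\to\Ch$ which is holomorphic in the first variable, injective in the second, and satisfies $h(\lambda_0,z)=z$. We say that $h$ {\em extends} if it is the restriction of a holomorphic motion of $\Ch$ over $\Omega$.

Any $N\ge3$ points of $E$ determine a holomorphic map from $\Omega$ to the moduli space $\M_{0,N}$ of spheres with $N$ ordered marked points. The motion has {\em trivial monodromy} if all these maps lift to the Teichm\"uller spaces $\T_{0,N}$. This condition is necessary for $h$ to extend, and it is automatic if $\Omega$ is simply connected. We say that $\Omega$ has the {\em extension property} if every motion over $\Omega$ with trivial monodromy extends.

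Sullivan and Thurston \cite{ST} and Bers and Royden \cite{BR} asked whether the disk has the extension property, and S\l odkowski \cite{Sl} proved that it does. There are simply connected manifolds of higher dimension which do not. To our knowledge, however, the problem has remained open for the basic higher-dimensional analogues of the disk.

\begin{Question}\label{Q}
Does S\l odkowski's theorem hold over the ball, over the polydisk, or over any bounded symmetric domain of dimension at least two?
\end{Question}

In this paper, we show that the answer is no in every case.

\begin{Theorem}[\bf Main Result]\label{Main}
Let $\Omega$ be a bounded symmetric domain, a bounded domain in $\C^n$ with $C^2$ boundary, or the interior of a compact bordered Riemann surface with nonempty border. Then $\Omega$ has the extension property if and only if it is biholomorphic to a domain in $\C$.

In all other cases, some motion of a finite set over $\Omega$ has trivial monodromy and does not extend. For domains with $C^2$ boundary in $\C^n$, $n\ge2$, five points suffice.
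\end{Theorem}

Five is the smallest possible number. Up to M\"obius transformations, a motion of four points with trivial monodromy is pulled back from the disk $\T_{0,4}$, so it extends.

The example over the ball is explicit. Let $\H$ be the upper half-plane, and realize the ball $\B^2$ as
$$\U=\{(\tau,w)\in\H\times\C : \Im\tau>|w|^2\}.$$
Let $\wp_\tau$ be the Weierstrass function of the lattice $\Lambda_\tau=\Z+\tau\Z$, and let $\eta$ be Dedekind's function. The five moving points are
\begin{equation}\label{five}
\infty,\qquad \wp_\tau\!\left(\frac12\right),\qquad \wp_\tau\!\left(\frac\tau2\right),\qquad \wp_\tau\!\left(\frac{1+\tau}2\right),\qquad \wp_\tau\!\left(\frac{1+w^2\eta(\tau)^2}{4}\right).
\end{equation}

\subsection{Motions with several parameters}
The standard counterexamples in higher dimension come from the work of Hubbard \cite{Hu} and Earle and Kra \cite{EK} on sections of universal curves: the tautological motion over $\T_{0,N}$ does not extend when $N\geq5$. For further examples, see \cite{Do}, \cite{Ea} and \cite{JM1}. In the examples known to us, the parameter space is chosen to fit the motion. In particular, $\T_{0,N}$ is not biholomorphic to any bounded convex domain \cite{Mar}, \cite{GM}.

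In the positive direction, the argument of Bers and Royden shows that a motion over the unit ball of a complex Banach space extends after restriction to the ball of radius $1/3$; see \cite{Mi}. By Theorem \ref{Main} and Proposition \ref{closed} below, the optimal radius is strictly less than $1$ for the Euclidean ball and the polydisk in every dimension $n\ge2$.

\subsection{The lifting problem}
Let $X$ be a surface of type $(g,n)$, and let $M(X)$ be the open unit ball of Beltrami coefficients on $X$. Earle, Kra and Krushkal \cite{EKK} deduced from S\l odkowski's theorem that every holomorphic map from the disk to $\T_{g,n}$ lifts holomorphically through the projection $M(X)\to\T_{g,n}$. We prove

\begin{Theorem}\label{Lift}
If $\dim_\C\T_{g,n}\ge2$, there is a holomorphic map $\B^2\to\T_{g,n}$ which has no holomorphic lift to $M(X)$.
\end{Theorem}

\subsection{Motions over Riemann surfaces}
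The extension problem over multiply connected surfaces was taken up by Chirka \cite{Ch} and by Beck, Jiang, Mitra and Shiga \cite{BJMS}. It is asserted in \cite{JM2} and \cite{Sh} that trivial monodromy is sufficient over every hyperbolic Riemann surface. Theorem \ref{Main} contradicts that assertion in positive genus; we have not tried to locate the discrepancy in the proofs given there. For plane domains the assertion is true, and we claim no novelty for this half of Theorem \ref{Main}. We include a short proof by Chirka's method.

\subsection{Outline}
Our starting point is the study of holomorphic retractions onto Teichm\"uller disks by Gekhtman and Markovic \cite{GM}, which builds on \cite{Mar} and \cite{Ge}. (See \cite{LM}, \cite{LS}, \cite{AANZ} for later work.) They restrict a hypothetical retraction to a polyplane $\H^k$ and obtain a left inverse of the diagonal. Such a function becomes nearly linear under a flow along the diagonal. Since that flow is recurrent modulo the mapping class group, the asymptotic information becomes an exact constraint, which an explicit example violates.

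We apply this idea with the arrows reversed. Suppose $f:\U\to\T_{g,n}$ restricts to a Teichm\"uller disk on $\{w=0\}$. A lift of $f$ attaches to almost every point of the surface a left inverse of the disk $\{w=0\}\subset\U$. The second-order terms of these left inverses converge along almost every geodesic ray in the disk. On the other hand, the ray keeps returning to a compact part of moduli space, with ever more complicated markings. Comparing these two facts gives an analytic criterion, Theorem \ref{criterion}, which the motion \eqref{five} violates. This is the content of Sections \ref{CRIT} and \ref{ETA}.

The bidisk and the bordered surfaces, treated in Sections \ref{BIDISK} and \ref{SURF}, need a different source of rigidity. There we use Schwarz reflection to confine a hypothetical extension to a finite-dimensional space of functions, and then obtain a contradiction from a first-order computation.

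Finally, extendability is a closed condition (Section \ref{LIMITS}), as is the existence of a retraction in \cite{GM}. This lets us transfer the examples from the ball and the bidisk to the other domains.

\section{Limits of holomorphic motions}\label{LIMITS}

In this section, we recall the $\lambda$-lemma and show that a failure to extend is already visible on finitely many points over a relatively compact set of parameters.

\subsection{Leaves}
We call the maps $h(\cdot,z)$ the {\em leaves} of the motion $h$. Any family of holomorphic maps $\Omega\to\Ch$ with pairwise disjoint graphs is the set of leaves of a motion, and we will specify motions in this way. Applying M\"obius transformations which depend holomorphically on the parameter, we can always arrange that $0,1,\infty$ are leaves.

We use two standard facts; see \cite{MSS}, \cite{BR}, and, for several parameters, \cite{Mi}.
\begin{enumerate}[label=(\roman*)]
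\item A holomorphic motion of $E$ is jointly continuous and extends to a holomorphic motion of $\overline E$.
\item If $H$ is a holomorphic motion of $\Ch$, then each $H(\lambda,\cdot)$ is a quasiconformal homeomorphism, and its Beltrami coefficient is a holomorphic function of $\lambda$ with values in $L^\infty$.
\end{enumerate}
In particular, whether a motion extends does not depend on the base point.

\begin{Lemma}\label{hull}
Let $H$ be a holomorphic motion of $\Ch$ which fixes $\infty$. If $z$ lies inside a Jordan curve $J\subset\C$, then $H(\lambda,z)$ lies in the convex hull of $H(\lambda,J)$ for every $\lambda$.
\end{Lemma}
{\em Proof:} A homeomorphism of $\C$ sends the inside of $J$ to the inside of its image. \qed

\subsection{Extendability is closed}

\begin{Proposition}\label{closed}
Let $\Omega_1\subset\Omega_2\subset\cdots$ be connected open sets which contain $\lambda_0$ and exhaust $\Omega$. If a motion $h$ of $E$ over $\Omega$ does not extend, then for some $j$ and some finite $E'\subset E$, the restriction of $h$ to $\Omega_j\times E'$ does not extend.
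\end{Proposition}
{\em Proof:} Normalize so that $0,1,\infty$ are leaves. Choose increasing finite sets $E_j\supset\{0,1,\infty\}$ whose union is dense in $E$, and a countable dense set $S\subset\Ch$ containing all of them. Suppose each $h|_{\Omega_j\times E_j}$ has an extension $H_j$. By Montel's theorem, we may assume that $H_j(\cdot,z)$ converges locally uniformly for every $z\in S$. The limits have distinct values at $\lambda_0$, so they have disjoint graphs by Hurwitz's theorem. By (i), this motion of $S$ extends to $\Ch$ and agrees with $h$ on $E$. \qed

Call $\Omega'$ an {\em approximate retract} of $\Omega$ if for each relatively compact open set $K\subset\Omega'$ there are holomorphic maps $K\to\Omega\to\Omega'$ whose composition is the inclusion.

\begin{Corollary}\label{transfer}
Let $\Omega'$ be a simply connected approximate retract of $\Omega$. If some motion of $N$ points over $\Omega'$ does not extend, then some motion of $N$ points over $\Omega$ has trivial monodromy and does not extend.
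\end{Corollary}
{\em Proof:} By Proposition \ref{closed}, the motion fails to extend over some relatively compact domain $K\subset\Omega'$. Pull it back by the corresponding map $\Omega\to\Omega'$. The result has trivial monodromy, and an extension of it would pull back to an extension over $K$. \qed

\section{The analytic criterion}\label{CRIT}

In this section, we thicken a Teichm\"uller disk to a holomorphic map from the ball, and we prove a necessary condition for this map to lift. Throughout, $\tau=x+iy$.

\subsection{Thickening the pillowcase disk}
Let $\ell(\tau)$ be the length of a shortest nonzero vector of $\Lambda_\tau$. Let $k:\H\to\C$ be a holomorphic function satisfying
\begin{equation}\label{adm}
y\,|k(\tau)|\le\ell(\tau).
\end{equation}
For $(\tau,w)\in\U$ we have $|w^2k(\tau)|<\ell(\tau)$, and hence $1+w^2k(\tau)\notin2\Lambda_\tau$. So $\wp_\tau\big((1+w^2k(\tau))/4\big)$ is never one of the four critical values of $\wp_\tau$. These five points form a holomorphic motion $h^k$ over $\U$, with base point $(i,0)$.

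Let $Y$ be the sphere marked at the five initial points, and let $f^k:\U\to\T_{0,5}$ be the classifying map of $h^k$, with $f^k(i,0)=Y$. By (ii), an extension of $h^k$ would give a holomorphic lift of $f^k$ to $M(Y)$.

Let $\phi$ be the quadratic differential on $Y$ with $\wp_i^*\phi=dz^2$, where $z=s+it$. The affine maps $s+it\mapsto s+\tau t$ descend to $Y$ and show that $f^k(\cdot,0)$ is the Teichm\"uller disk generated by $\phi$. Near each point of this disk, $\T_{0,5}$ has holomorphic coordinates $(\tau,v)$, where the fifth point is $\wp_\tau(v)$ and $v$ is close to $1/4$. In these coordinates,
\begin{equation}\label{coord}
f^k(\tau,w)=\Big(\tau,\ \tfrac14+\tfrac14w^2k(\tau)\Big).
\end{equation}

Suppose $\dim_\C\T_{g,n}\ge2$. By taking successive quotients by involutions, the Appendix of \cite{GM} constructs a surface $X$ of type $(g,n)$ and a branched cover $\pi:X\to Y$ with the following properties. The branch values and the images of marked points are marked, and every unmarked preimage of a marked point is ramified. Thus pulling back Beltrami coefficients defines a holomorphic map $\iota:\T_{0,5}\to\T_{g,n}$, and integrable holomorphic quadratic differentials pull back to differentials of the same kind. For $(g,n)=(0,5)$, both $\pi$ and $\iota$ are the identity.

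Define the {\em thick part} of $\H$ to be $\Theta=\{\tau:\ell(\tau)^2\ge y\}$.

\begin{Theorem}\label{criterion}
Suppose $\iota\circ f^k$ has a holomorphic lift to $M(X)$. Then for almost every $x\in\R$, and every sequence $\tau_j=x+iy_j$ in $\Theta$ with $y_j\to0$,
$$\sqrt{y_j}\,k(\tau_j)\to0.$$
\end{Theorem}

\subsection{Left inverses}
We first record the rigidity of left inverses of the disk $\{w=0\}$.

\begin{Lemma}\label{left}
Let $m:\U\to\H$ be holomorphic with $m(\tau,0)=\tau$. Then
$$m(\tau,w)=\tau+w^2b(\tau)+O(w^3),\qquad |b|\le2.$$
\end{Lemma}
{\em Proof:} Write $m=\tau+\sum_{j\ge1}c_j(\tau)w^j$. The function $m(\tau,\cdot)$ has positive imaginary part on $\{|w|<\sqrt y\}$, so Carath\'eodory's coefficient inequality gives $|c_j(\tau)|y^{j/2}\le2y$. Hence $|c_2|\le2$. Also $|c_1|\le2\sqrt y$, so $c_1$ vanishes by reflection across $\R$. \qed

Let $\mathbb T=\C/\Lambda_i$, with coordinates $(s,t)$.

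\begin{Proposition}\label{linear}
Suppose $\iota\circ f^k$ has a holomorphic lift. Then there is a holomorphic map $b:\H\to L^\infty(\mathbb T)$ with $\|b\|_\infty\le2$, and for each $\tau$ there is a function $q_\tau\in W^{1,p}(\mathbb T)$, for some $p>2$, such that
\begin{equation}\label{dbar}
(\partial_t-\tau\partial_s)q_\tau=b(\tau),\qquad q_\tau(\tfrac14)-q_\tau(0)=\tfrac14k(\tau).
\end{equation}
\end{Proposition}
{\em Proof:} Let $\mu$ be a lift. Then $\mu(i,0)$ is the coefficient of a self-map of $X$ homotopic to the identity. Precomposing with the inverse of this map, we may assume $\mu(i,0)=0$. Put $\mu_0=|\pi^*\phi|/\pi^*\phi$, and define a holomorphic map $m:\U\to L^\infty(X)$ by
$$\mu=\frac{i-m}{i+m}\,\mu_0.$$
Each $m(\tau,w)$ takes its essential values in a compact subset of $\H$. The Schwarz lemma gives $\|\mu(\tau,0)\|_\infty\le\left|\frac{i-\tau}{i+\tau}\right|$. But $\mu(\tau,0)$ is equivalent to the Teichm\"uller coefficient $\frac{i-\tau}{i+\tau}\mu_0$. By Teichm\"uller's uniqueness theorem the two are equal, that is, $m(\tau,0)\equiv\tau$.

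Lemma \ref{left} now applies to the average of $m$ over any set of positive area. Therefore
$$m(\tau,w)=\tau+w^2b_X(\tau)+O(w^3),$$
where $b_X:\H\to L^\infty(X)$ is holomorphic and bounded by $2$. Let $b_Y(\tau)\in L^\infty(Y)$ be the average of $b_X(\tau)$ over the fibers of $\pi$, and put $b(\tau)=b_Y(\tau)\circ\wp_i$.

Fix $\tau$, and let $\phi_\tau$ be the terminal differential on $Y_\tau=f^k(\tau,0)$. Let $\xi$ be the tangent vector at $Y_\tau$ with coordinates $(0,k(\tau)/4)$. Comparing terms of order $w^2$ in \eqref{coord}, we see that $d\iota(\xi)$ is represented by the Beltrami differential
$$\frac{i}{2y}\,b_X(\tau)\,\frac{|\pi^*\phi_\tau|}{\pi^*\phi_\tau}.$$
Pair it with $\pi^*\psi$, for an arbitrary integrable holomorphic quadratic differential $\psi$ on $Y_\tau$, and divide by $\deg\pi$. This shows that $\xi$ is represented by $\frac{i}{2y}b_Y(\tau)|\phi_\tau|/\phi_\tau$.

For small $u\in\C$, let $G_u$ be the quasiconformal homeomorphism of $\C$ which fixes $0$ and $1$ and solves
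\begin{equation}\label{belt}
\partial_tG_u=(\tau+u\,b(\tau))\,\partial_sG_u.
\end{equation}
The coefficient is even and $\Lambda_i$-periodic. So $G_u$ is odd, conjugates $\Lambda_i$ to $\Lambda_{G_u(i)}$, and descends to $Y$. It defines the point of $\T_{0,5}$ with coordinates $(G_u(i),G_u(1/4))$. By the previous paragraph, this path has tangent vector $\xi$ at $u=0$.

By the Ahlfors--Bers theorem \cite{AB}, $u\mapsto G_u$ is holomorphic near $0$ with values in $W^{1,p}_{\rm loc}$ for some $p>2$. Let $q_\tau=\partial_uG_u|_{u=0}$. The first coordinate of $\xi$ shows that $q_\tau$ is periodic, and the second gives $q_\tau(1/4)-q_\tau(0)=k(\tau)/4$. Since $G_0=s+\tau t$, differentiating \eqref{belt} gives the differential equation in \eqref{dbar}. \qed

\subsection{Flowing to the boundary}
We now follow the solutions $q_\tau$ along a geodesic ray.

{\em Proof of Theorem \ref{criterion}:} The map $b$ is bounded and holomorphic with values in the Hilbert space $L^2(\mathbb T)$. By Fatou's theorem, for almost every $x$ the functions $b(x+iy)$ converge in norm to some $b^*$ as $y\to0$. Fix an irrational $x$ with this property, and let $\tau_j$ be as in the statement. Put
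$$u_j=\sqrt{y_j}\,\Big(q_{\tau_j}-\int_{\mathbb T}q_{\tau_j}\Big).$$
By \eqref{dbar}, it suffices to show that $u_j\to0$ uniformly.

Taking Fourier coefficients in \eqref{dbar} gives
$$\|u_j\|_2^2=\frac1{4\pi^2}\sum_{(m,n)\ne(0,0)}\frac{y_j}{|n-m\tau_j|^2}\,\big|\widehat{b(\tau_j)}(m,n)\big|^2.$$
Each weight $y_j/|n-m\tau_j|^2$ is at most $1$ because $\tau_j\in\Theta$, and it tends to $0$ because $x$ is irrational. Replacing $b(\tau_j)$ by $b^*$ changes the square root of the sum by at most $\|b(\tau_j)-b^*\|_2$. So $\|u_j\|_2\to0$ by dominated convergence.

Now use the coordinate $\zeta=(s+\tau_jt)/\sqrt{y_j}$. It preserves area, and disks of radius $r<1/2$ embed in $\mathbb T$ because $\tau_j\in\Theta$. We have $\partial_t-\tau_j\partial_s=-2i\sqrt{y_j}\,\partial_{\bar\zeta}$, so $|\partial_{\bar\zeta}u_j|\le1$. By the Cauchy--Pompeiu formula, the value of $u_j$ at any point differs from its mean over the concentric disk of radius $r$ by at most $2r$. Thus
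$$\sup|u_j|\le\frac{\|u_j\|_2}{\sqrt\pi\,r}+2r.$$
Let $j\to\infty$ and then $r\to0$. \qed

\section{Five points over the ball}\label{ETA}

In this section, we show that $k=\eta^2$ violates the criterion. Recall that
$$\eta(\tau)=e^{\pi i\tau/12}\prod_{n\ge1}(1-e^{2\pi in\tau})$$
has no zeros in $\H$ and that $\sqrt y\,|\eta|^2$ is invariant under $\mathrm{SL}_2(\Z)$. The function $\ell/\sqrt y$ is also invariant.

\begin{Theorem}\label{ball}
The points \eqref{five} form a holomorphic motion over $\U$ which does not extend. Moreover, none of the maps $\iota\circ f^{\eta^2}:\U\to\T_{g,n}$ has a holomorphic lift.
\end{Theorem}
{\em Proof:} By invariance, it suffices to check \eqref{adm} on the standard fundamental domain, where $\ell=1$ and $y\ge\sqrt3/2$. There,
$$y|\eta|^2\le ye^{-\pi y/6}\prod_{n\ge1}\big(1+e^{-\pi\sqrt3\,n}\big)^2\le\frac6{\pi e}\cdot1.01<1.$$
So \eqref{five} is the motion $h^{\eta^2}$.

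The set $\Theta$ is invariant and meets the fundamental domain in the compact set where $y\le1$. Hence $\sqrt y\,|\eta|^2$ has a positive lower bound on $\Theta$.

The complement of $\Theta$ is the union of the open horodisks $\{|n-m\tau|^2<y\}$, indexed by primitive vectors $\pm(m,n)$. They are pairwise disjoint, since $\Lambda_\tau$ has covolume $y$. The vertical ray ending at an irrational $x$ eventually leaves each of them. By connectedness, it meets $\Theta$ at arbitrarily small heights.

So the conclusion of Theorem \ref{criterion} fails at every irrational $x$, and $\iota\circ f^{\eta^2}$ does not lift. Taking $(g,n)=(0,5)$ shows that the motion does not extend. \qed

This proves Theorem \ref{Lift}.

{\em Remark:} The same proof applies to $k=\vn\eta^2$ for $0<\vn\le1$. For $\vn=0$ the motion extends. Thus arbitrarily small perturbations of this kind destroy extendability.

\section{The bidisk}\label{BIDISK}

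In this section, we construct a motion over $\H^2$ which does not extend. Its leaves are real polynomials, indexed by a circle and five points inside it. The circle forces all leaves inside it to be polynomials, and the five points leave no room for one at their center.

\subsection{Polynomials without zeros}
Let $W$ be the six-dimensional space of polynomials
$$P=A(\lambda_1)+\lambda_2B(\lambda_1),$$
where $A$ and $B$ are real of degree at most two. Fix a norm on $W$. Write
$$A'B-AB'=a+2b\lambda_1+c\lambda_1^2,\qquad \delta(P)=ac-b^2.$$

\begin{Lemma}\label{stable}
If $\delta(P)>0$ and $a+c>0$, then $P$ has no zero in $\H^2$. If $P$ has no zero in $\H^2$, then $\delta(P)\ge0$.
\end{Lemma}
{\em Proof:} We use the classical B\'ezout identity
$$\Im\big(A(\lambda)\overline{B(\lambda)}\big)=\Im\lambda\cdot\big(a+2b\Re\lambda+c|\lambda|^2\big).$$
Under the first hypothesis, the right side is positive on $\H$, so $\Im(P\overline B)>0$ on $\H^2$. Under the second, $-A/B$ takes no value in $\H$ at a point of $\H$ where $B\ne0$. So the left side is nonnegative on $\H$. Letting $\lambda$ tend to the real axis, we find that $a+2b\lambda+c\lambda^2\ge0$ on $\R$. \qed

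For $z=(x,y)\in\R^2$ and $R\in W$, put
$$P_z=(x+y\lambda_1)(\lambda_1+\lambda_2),\qquad \widehat R(z)=-y^3R(-x/y,\,x/y).$$
The map $R\mapsto\widehat R$ records the restriction of $R$ to the line $\lambda_1+\lambda_2=0$. It is a linear surjection from $W$ onto the cubic forms on $\R^2$, with kernel $\{P_z:z\in\R^2\}$. Fix a linear right inverse $\sigma$.

\begin{Lemma}\label{expand}
Uniformly for $|z|=1$ and $\|R\|\le1$, we have $\delta(P_z+R)=\widehat R(z)+O(\|R\|^2)$.
\end{Lemma}
{\em Proof:} For $P_z$ we have $A'B-AB'=(x+y\lambda_1)^2$, so $(a,b,c)=(x^2,xy,y^2)$ and $\delta(P_z)=0$. Let $D=\dot a+2\dot b\lambda_1+\dot c\lambda_1^2$ be the derivative of $A'B-AB'$ at $P_z$ in the direction $R$. By continuity we may assume $y\neq0$. Put $t=-x/y$. The derivative of $\delta$ is
$$\dot ay^2-2\dot bxy+\dot cx^2=y^2D(t).$$
The coefficients of $P_z$ satisfy $A(t)=B(t)=0$, $A'(t)=ty$ and $B'(t)=y$. Hence $D(t)=-yR(t,-t)$, and $y^2D(t)=\widehat R(z)$. \qed

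\subsection{The pentagon}
Let $z_1,\dots,z_5$ be the vertices of a regular pentagon on the unit circle of $\R^2$, and let $Z$ be their union with the circle $|z|=2$. To each point of $Z$ attach a cubic form:
$$G_{z_j}(v)=19\langle v,z_j\rangle|v|^2-20\langle v,z_j\rangle^3,\qquad G_z(v)=60\langle v,z\rangle|v|^2\quad(|z|=2).$$
The map $z\mapsto G_z$ is Lipschitz on $Z$.

\begin{Lemma}\label{pentagon}
\leavevmode
\begin{enumerate}[label=\normalfont(\alph*)]
\item If $z,z'\in Z$ and $v=z-z'$, then $(G_z-G_{z'})(v)\ge\frac13|v|^4$.
\item Every cubic form $G$ satisfies $\sum_{j=1}^5(G_{z_j}-G)(z_j)=-5$.
\end{enumerate}
\end{Lemma}
{\em Proof:} (a) The left side is symmetric in $z$ and $z'$. For two points of the circle it is $60|v|^4$. For two vertices, $\langle v,z\rangle=-\langle v,z'\rangle=|v|^2/2$, so it is $|v|^4(19-5|v|^2)$, and $|v|^2\le(5+\sqrt5)/2<3.7$. If $|z|=2$ and $z'$ is a vertex, then $\langle v,z\rangle\ge2$ and $|v|\le3$. So it is at least $120|v|^2-39|v|^3\ge3|v|^2\ge\frac13|v|^4$.

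(b) We have $G_{z_j}(z_j)=-1$. On the unit circle a cubic form has only the frequencies $\pm1$ and $\pm3$, so $\sum_j G(z_j)=0$. \qed

{\em Remark:} With linear forms in place of cubic ones, positivity in (a) is the usual monotonicity, and Minty's theorem \cite{Min} would provide a compatible value at the origin. Part (b) shows that the cubic analogue of Minty's theorem is false. The choice of a pentagon was suggested by the sign pattern of stresses in cofactor rigidity \cite{Wh}.

\begin{Theorem}\label{bidisk}
For all small $\vn>0$, the polynomials
$$h_z=P_z+\vn\,\sigma(G_z),\qquad z\in Z,$$
together with $\infty$, are the leaves of a holomorphic motion over $\H^2$ which does not extend.
\end{Theorem}
{\em Proof:} All implied constants are independent of $\vn$. Let $v=z-z'\neq0$ and $e=v/|v|$. Then
$$h_z-h_{z'}=|v|\,(P_e+\vn R),\qquad R=\sigma(G_z-G_{z'})/|v|.$$
Here $\|R\|$ is uniformly bounded, and $\widehat R(e)\ge1/3$ by Lemma \ref{pentagon}(a). The polynomial $P_e+\vn R$ has $a+c=1+O(\vn)$, and $\delta\ge\vn/3-O(\vn^2)$ by Lemma \ref{expand}. For small $\vn$ it has no zeros, by Lemma \ref{stable}. So we have a motion.

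Suppose that it extends, and take $(i,i)$ as base point. Since $h_z(i,i)=2i(x+iy)+O(\vn)$, the Jordan curve $\{h_z(i,i):|z|=2\}$ surrounds $0$, and no $h_{z_j}(i,i)$ is $0$. Let $g$ be the leaf of the extension with $g(i,i)=0$. By Lemma \ref{hull},
\begin{equation}\label{trap}
|g|\le\max_{|z|=2}|h_z|,\qquad|\Im g|\le\max_{|z|=2}|\Im h_z|\qquad\text{on }\H^2.
\end{equation}

We claim that $g\in W$. Let $p\in\R^2$, and let $d\in\R^2$ have positive entries. By \eqref{trap} and Schwarz reflection, $\zeta\mapsto g(p+\zeta d)$ extends to an entire function of at most cubic growth. So the fourth derivative $\partial_d^4g$ vanishes on $\R^2+\H d$. This is a real hypersurface in $\H^2$, so $\partial_d^4g\equiv0$. As $d$ ranges over an open set, $g$ is a polynomial. Now \eqref{trap} shows that $g$ is real, of degree at most two in $\lambda_1$, and of degree at most one in $\lambda_2$.

Next, $\|g\|=O(\vn)$. Indeed, \eqref{trap} persists at real points and gives $g(t,-t)=O(\vn)$ for $-1\le t\le1$. So $\widehat g=O(\vn)$. Also $g(i,i)=0$, and the linear map $R\mapsto(\widehat R,R(i,i))$ is injective on $W$.

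Finally, $h_{z_j}-g$ has no zero in $\H^2$. By Lemmas \ref{stable}, \ref{expand} and \ref{pentagon}(b),
$$0\le\sum_{j=1}^5\delta(h_{z_j}-g)=\sum_{j=1}^5(\vn G_{z_j}-\widehat g)(z_j)+O(\vn^2)=-5\vn+O(\vn^2).$$
This is impossible for small $\vn$. \qed

\section{Bordered surfaces and the main theorem}\label{SURF}

In this section, we settle the one-dimensional cases and then assemble the proof of Theorem \ref{Main}.

\subsection{Plane domains}
The following argument is Chirka's \cite{Ch}.

\begin{Proposition}\label{plane}
Every domain $\Omega\subset\C$ has the extension property.
\end{Proposition}
{\em Proof:} By Proposition \ref{closed}, it suffices to extend a finite motion with trivial monodromy over a relatively compact domain $\Omega'\subset\Omega$. Normalize so that $0,1,\infty$ are leaves. The classifying map takes values in $\T_{0,N}$, which is diffeomorphic to a vector space. Multiply it by a cutoff function equal to $1$ on $\Omega'$. This extends the finite leaves from $\Omega'$ to smooth functions $p_j:\C\to\C$ which have disjoint graphs and are constant outside a compact set.

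Let $\chi$ be a smooth bump function with $\chi(0)=1$ which vanishes at all values of $p_i-p_j$, $i\ne j$. Put
$$\psi(\lambda,w)=\sum_j\chi(w-p_j(\lambda))\,\bar\partial p_j(\lambda).$$
Let $\mathcal C$ be the Cauchy transform. For $z\in\C$, the continuous self-map $f\mapsto z+\mathcal C[\psi(\cdot,f)]$ of $C(\Ch)$ has relatively compact image. By Schauder's theorem, there is a solution $f_z$ of $\bar\partial f=\psi(\cdot,f)$ with $f_z(\infty)=z$.

The difference $g$ of two solutions satisfies $\bar\partial g=Ag$, where the size and the support of $A$ are uniformly bounded. Liouville's theorem gives $g=g(\infty)e^{\mathcal CA}$. Thus $f_z$ is unique, and $z\mapsto f_z(\lambda)$ is a bi-Lipschitz map of $\C$, hence a homeomorphism. The $f_z$ are holomorphic on $\Omega'$, and the $p_j$ are among them. \qed

\subsection{Two maps to the half-plane}
Let $\Omega$ be the interior of a compact bordered surface of genus $p\ge1$ whose border $\Gamma$ has $r\ge1$ components. Its double $\widehat\Omega$ has genus $g=2p+r-1\geq r$. Call a meromorphic function or differential on $\widehat\Omega$ {\em real} if it is real along $\Gamma$.

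\begin{Lemma}\label{pair}
There are disjoint nonempty finite sets $F,G\subset\Gamma$ and real meromorphic functions $\beta,\zeta$ mapping $\Omega$ to $\H$ such that:
\begin{enumerate}[label=\normalfont(\alph*)]
\item The poles of $\beta$ and $\zeta$ are simple and form the sets $F$ and $F\cup G$, respectively.
\item The real meromorphic functions with at most simple poles, all in $F\cup G$, form the real span of $1,\beta,\zeta$.
\item The values of $\beta$ on $G$ are nonzero, and both signs occur.
\end{enumerate}
\end{Lemma}
{\em Proof:} We use Ahlfors' description of maps to $\H$ by their residues \cite{Ah}. Parametrize $\Gamma$ real-analytically by $t$, so that $\Omega$ lies locally in $\{\Im t>0\}$. Let $V\cong\R^g$ be the space of real holomorphic differentials, and define $e:\Gamma\to V^*$ by $e(a)(\omega)=(\omega/dt)(a)$. Given distinct $a_j\in\Gamma$ and real $c_j$, the Riemann--Roch theorem says that a real meromorphic function whose principal parts are exactly $-c_j/(t-t(a_j))$ exists if and only if $\sum c_je(a_j)=0$. If all $c_j$ are positive, the function maps $\Omega$ to $\H$, by the maximum principle.

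By Stokes' theorem, $\int_\Gamma e\,dt=0$, so $0$ is in the convex hull of $e(\Gamma)$. The Fenchel--Bunt theorem \cite{HR} states that if a compact subset of $\R^g$ has at most $g$ components, then each point of its convex hull is a convex combination of at most $g$ of its points. So a set $F\subset\Gamma$ of least cardinality with $0$ in the convex hull of $e(F)$ has $|F|\le g$. (Compare the degree bound of Gabard \cite{Ga}.) By minimality, the vectors $e(a)$, $a\in F$, satisfy a single linear relation up to scale, and its coefficients are positive. This relation defines $\beta$. The span $U$ of $e(F)$ has codimension $m=g-|F|+1\geq1$.

Let $\bar e:\Gamma\to V^*/U$ be the induced map. A nonzero $\omega\in V$ has finitely many zeros, and it takes both signs on $\Gamma$. By the first fact, we can inductively choose a countable dense set $S\subset\Gamma\setminus F$ on which $\beta$ is injective, and such that any $m$ of its points have independent images under $\bar e$. By the second, $0$ is in the convex hull of $\bar e(S)$. Carath\'eodory's theorem gives a set $G\subset S$ of exactly $m+1\ge2$ points whose images satisfy a single relation, with positive coefficients.

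Thus the relations among the vectors $e(a)$, $a\in F\cup G$, form a plane. Adding a large multiple of the first relation, we find one with all coefficients positive. It defines $\zeta$, and (a) and (b) follow. To obtain (c), subtract a suitable real constant from $\beta$. \qed

\begin{Lemma}\label{nozero}
Let $K$ be a compact set of unit vectors $(x,y)\in\R^2$ for which $x+y\beta$ has no zero on $G$. Then $x+y\beta+u\zeta$ has no zero in $\Omega$ for all $(x,y)\in K$ and all sufficiently small real $u$.
\end{Lemma}
{\em Proof:} Regard the function as a section of $\mathcal O(F+G)$ on $\widehat\Omega$. For $u=0$, its zero divisor is $G+\beta^{-1}(-x/y)$. This consists of distinct points of $\Gamma$, since $\beta$ sends $\Omega$ to $\H$ and its mirror image to $-\H$. The zeros move continuously and are symmetric under reflection in $\Gamma$. So they stay on $\Gamma$ for small $u$, uniformly over $K$. \qed

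\subsection{Positive genus}

\begin{Theorem}\label{surface}
There is a motion of a Jordan curve and $\infty$ over $\Omega$ which has trivial monodromy and does not extend.
\end{Theorem}
{\em Proof:} Consider the finitely many unit vectors $(x,y)$ for which $x+y\beta$ vanishes somewhere on $G$. Choose a closed symmetric neighborhood $N$ of them in the unit circle which contains no horizontal or vertical vector. Let $\rho$ be a smooth $2\pi$-periodic real function, supported close to $2\pi\Z$, with $\rho'(0)=2$ and $\sup|\rho|$ small. Put $u(\theta)=\sin\theta-\rho(\theta)$ and
$$h_\theta=\cos\theta+\beta\sin\theta+\vn\,u(\theta)\,\zeta,\qquad\theta\in\R/2\pi\Z.$$

{\bf The graphs are disjoint.} A difference of two of these functions has the form $\Delta x+\beta\,\Delta y+\vn\zeta\,\Delta u$, where $(\Delta x,\Delta y)$ is a chord of the unit circle. Suppose the direction of the chord is not in $N$. Since $|\Delta u|$ is at most a constant times the length of the chord, Lemma \ref{nozero} shows that the difference has no zeros for small $\vn$.

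Suppose the direction is in $N$. If neither endpoint is in the support of $\rho$, then $\Delta u=\Delta y\neq0$. Otherwise one endpoint is close to $(1,0)$, so $|\Delta y|$ is bounded below in terms of $N$ alone. Since $\sup|\rho|$ is small, in both cases $\Delta u\,\Delta y>0$. Then the imaginary part of the difference has no zeros in $\Omega$.

Thus the $h_\theta$, together with $\infty$, define a motion for all small $\vn\ge0$. For $\vn=0$ it is pulled back from $\H$ by $\beta$. So its maps to moduli spaces are null-homotopic for all small $\vn$, and the monodromy is trivial.

{\bf The leaves inside the curve.} Let $\vn>0$ be small, and suppose that the motion extends. By Lemma \ref{hull}, a leaf $\gamma$ inside the curve satisfies
$$|\gamma|\le C(1+|\beta|+|\zeta|),\qquad|\Im \gamma|\le C\Im(\beta+\zeta).$$
By reflection, $\gamma$ is a real meromorphic function with at most simple poles in $F\cup G$. So it lies in the real span of $1,\beta,\zeta$.

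{\bf Blowing up at $\theta=0$.} Let $\xi=\partial_\theta h_\theta|_{\theta=0}=\beta-\vn\zeta$. It has no zeros in $\Omega$, by Lemma \ref{nozero}. For one choice of sign and all small $s>0$, the point $h_0(\lambda_0)\pm is\,\xi(\lambda_0)$ lies inside the curve. Let $\gamma_s$ be the leaf through it, and put
$$f_s=\frac{\gamma_s-h_0}{s\,\xi}.$$
For each real $c$, the functions $(h_{cs}-h_0)/(s\xi)$ tend to $c$ locally uniformly as $s\to0$, and their graphs are disjoint from that of $f_s$. In particular, $(\gamma_s-h_0)/(h_s-h_0)$ omits $0$ and $1$. By Montel's theorem, a subsequence of the $f_s$ converges to a holomorphic function $f$ with $f(\lambda_0)=\pm i$. By Hurwitz's theorem, $f$ omits every real value. Moreover, $f\xi$ lies in the span of $1,\beta,\zeta$. After changing the sign of $f$ if necessary and subtracting a real constant, we have
$$f=\frac{A+B\zeta}{\beta-\vn\zeta}:\Omega\to\H,\qquad A,B\in\R.$$

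{\bf No such map exists.} Wherever $f$ is finite on $\Gamma$, its derivative along $\Gamma$ must be positive. At $b\in G$, use the positively oriented coordinate $t=-1/\zeta$. Then $f=(At-B)/(\beta t+\vn)$, and positivity of the derivative means
$$\vn A+B\beta(b)>0.$$
By Lemma \ref{pair}(c), it follows that $A>0$ and $|B|\le C\vn A$, with $C$ independent of $\vn$.

At a point of $F$, use $t=-1/\beta$ and write $t\zeta=-c_0+c_1t+O(t^2)$. There,
$$\frac{df}{dt}(0)=-\frac{A(1-\vn c_0)+Bc_1}{(1-\vn c_0)^2}.$$
This is negative for small $\vn$, a contradiction. \qed

\subsection{Proof of the main theorem}
We combine the three examples with the results of Section \ref{LIMITS}.

{\em Proof of Theorem \ref{Main}:} Plane domains have the extension property by Proposition \ref{plane}. Suppose that $\Omega$ is not a plane domain.

If $\Omega$ is the interior of a bordered surface, then it has positive genus. Apply Theorem \ref{surface}, and pass to a finite subset by Proposition \ref{closed}.

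If $\Omega\subset\C^n$ has $C^2$ boundary, then $n\ge2$, and $\B^2$ is an approximate retract of $\Omega$ by Lemma \ref{squeeze} in the Appendix. Theorem \ref{ball} and Corollary \ref{transfer} give the required motion of five points.

Finally, let $\Omega$ be a bounded symmetric domain. If it has rank one, it is a ball, and the previous case applies. Otherwise, its Harish-Chandra realization is the unit ball of a norm, and by the polydisk theorem \cite{Wo} some linear slice is a bidisk. Extending the two coordinates by the Hahn--Banach theorem gives a retraction onto that slice. Now apply Theorem \ref{bidisk}, Proposition \ref{closed} and Corollary \ref{transfer}. \qed

{\em Remark:} We do not know whether any bounded domain in $\C^n$, $n\ge2$, has the extension property. Our arguments do not cover all convex domains with rough boundary, and they give no explicit bound on the number of points needed over the bidisk.

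\section{Appendix: Domains with $C^2$ boundary}

The following fact is known from the theory of squeezing functions \cite{DGZ}, \cite{KZ}. We include a proof by scaling.

\begin{Lemma}\label{squeeze}
Let $\Omega\subset\C^n$, $n\geq 2$, be a bounded domain with $C^2$ boundary. For every compact $K\subset\B^n$, there is a holomorphic embedding $\Omega\to\B^n$ whose image contains $K$.
\end{Lemma}
{\em Proof:} Enclose $\Omega$ in a ball whose boundary touches $\partial\Omega$, and apply a Cayley transform. We may then assume that $\Omega\subset\{(\tau,w)\in\C\times\C^{n-1}:\Im\tau>|w|^2\}$ and $0\in\partial\Omega$. Near $0$, the domain is $\{\Im\tau>\varphi(\Re\tau,w)\}$, where $\varphi\ge|w|^2$ is $C^2$ and $\varphi(0)=0$. As $s\to0$, the functions $s^{-2}\varphi(s^2x,sw)$ converge locally uniformly to a real quadratic form $Q(w)\ge|w|^2$. Put
$$\Omega_s=\{(\tau,w):(s^2\tau,sw)\in\Omega\},\qquad D=\{\Im\tau>Q(w)\}.$$
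Write $Q=L+\Re B$, with $L$ Hermitian positive definite and $B$ complex quadratic. The substitution $\tau\mapsto\tau-iB(w)$ shows that $D$ is biholomorphic to $\B^n$. So we may regard $K$ as a subset of $D$.

Define an injective holomorphic map on $\H\times\C^{n-1}$ by
$$\Phi(\tau,w)=(\tau+i\vn,\ \chi(\tau)w),\qquad\chi(\tau)=(1-\vn)(1-i\tau)^{-\kappa}.$$
We have $|\chi|\le1-\vn$ and $|\arg\chi|\le\kappa\pi/2$. So we can choose $\kappa\in(0,\vn)$ such that $Q(\chi(\tau)w)\le Q(w)$ everywhere. Fix $\vn$ so small that $K=\Phi(K')$ for a compact set $K'\subset D$. Then $K'\subset\Omega_s$ for small $s$.

It remains to check that $\Phi(\Omega_s)\subset D$. There is an $R$ such that $Q(\chi(\tau)w)\le|w|^2$ whenever $|\tau|\ge R$, and $|w|^2<\Im\tau$ on $\Omega_s$. This deals with the points where $|\tau|\ge R$. The remaining points of $\Omega_s$ lie in a fixed bounded set, so for small $s$ they satisfy $\Im\tau+\vn>Q(w)\ge Q(\chi(\tau)w)$. \qed

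\end{document}
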